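\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Weakly mixing gases in typical vessels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ point particles in a vessel in $\R^d$, $d\ge3$, interacting through a fixed analytic pair potential with a repulsive core (for example Coulomb or Lennard-Jones). We prove that for a dense $G_\delta$ set of $C^1$ vessels, for every $N$ and almost every energy, the motion is weakly mixing on each connected component of the energy surface.
\end{abstract}
\maketitle

\section{Introduction}
A classical gas is a finite set of particles which interact in pairs and bounce elastically off the wall of a vessel. Its energy is a first integral, and Boltzmann's ergodic hypothesis asserts that the motion is ergodic once the energy is fixed. The main success in this direction, begun by Sinai and completed by Sim\'anyi, is the ergodicity of hard balls on a torus \cite{S2}. For hard balls in a vessel, ergodicity is known for two balls in special containers \cite{S1,BT}, and in tables which keep each ball in its own cell \cite{BLPS}. Recently Smirnov has excluded additional first integrals polynomial in the momenta for hard balls in a box \cite{Sm}.

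For the potentials used in physics the problem has remained open, and the known results point the other way. Smooth generic Hamiltonians are not ergodic \cite{MM}. Rom-Kedar and Turaev have shown that smoothly confined repelling particles are, under mild conditions, non-ergodic at all high energies \cite{RT}. The ergodic examples of Donnay and Liverani \cite{DL} use specially designed potentials and reduce to a single particle. We know of no earlier example of a vessel in which three or more Coulomb or Lennard-Jones particles move ergodically.

Category arguments in ergodic theory go back to Oxtoby and Ulam \cite{OU}. For one free particle they gave weakly mixing polygons \cite{GK,MT,CF}, and a recent preprint obtains weak mixing in all irrational triangles by analytic methods \cite{O}. The scheme we use is that of M\'alaga Sabogal and Troubetzkoy \cite{MT}, who built on \cite{GK}. They approximate a table by one made of tiny cells, whose discrete spectrum is almost invisible to a fixed observable. They record this in a finite-time inequality, valid for most values of the first integral and stable under perturbation. Baire's theorem then gives weak mixing for almost every value of the integral.

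In this article we apply the scheme to a gas, with the cells placed on the wall. We show that the ergodic hypothesis, and even weak mixing, holds in a typical $C^1$ vessel for any number of particles. The interaction is not perturbed and the gas need not be dilute. The wall is only $C^1$, and in view of \cite{RT} one should not expect such a theorem for very smooth walls.

Two other ideas are borrowed. A finely structured wall imitates a random reflection \cite{F,ABS}. Noise acting at the boundary can spread through a mechanical system \cite{GKI}, and this can be detected by commutators \cite{EPR}. The new step is to make one particle glide along the wall and to use it as a probe of all the others.

\section{Definitions and main results}
A \emph{vessel} is a bounded open set $\Omega\subset\R^d$ whose boundary, the \emph{wall}, is a connected $C^1$ hypersurface. We write $\Omega=\{\psi<0\}$, where $\psi$ is defined on a large ball and $\nabla\psi\ne0$ on the wall. With the $C^1$ topology the set of vessels is locally an open set of graphs over a smooth hypersurface, so it is a Baire space.

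A \emph{potential} is a real analytic function $\varphi:(0,\infty)\to\R$ which is bounded below and tends to $+\infty$ at $0$. Examples are $r^{-s}$ with $s>0$, $e^{-r}/r$ and $r^{-12}-r^{-6}$. We write $\varphi(x)$ for $\varphi(|x|)$ and put
$$V(q)=\sum_{i<j}\varphi(q_i-q_j),\qquad H=\tfrac12|v|^2+V(q),\qquad w_i=-\nabla_{q_i}V .$$
The particles move by $\dot q_i=v_i$, $\dot v_i=w_i$, and are reflected specularly at the wall. When the energy is bounded, so are the speeds and the forces. In particular the motion without a wall is a complete analytic flow, which we call the \emph{free flow}.

The \emph{energy surface} $\Sigma_E$ consists of the states with $q\in\Omega^N$, $V(q)<E$ and $H=E$. It has coordinates $(q,\theta)$, where $\theta=v/|v|\in\mathbb S^{dN-1}$, and carries the finite microcanonical measure
$$d\mu_E=(E-V(q))^{dN/2-1}\,dq\,d\theta .$$
A \emph{hit} is a state with a particle on the wall. It is \emph{regular} if there is only one such particle and its velocity is transversal to the wall. The measure $\mu_E$ induces the \emph{flux} measure on hits. For bounded $E$, the flux through a part of the wall is at most a constant times its area. A \emph{flight} is the motion between consecutive hits.

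The orbits with an irregular hit form a null set. For tangencies this is Sard's theorem applied to the $C^1$ map $(\text{hit},\text{time})\mapsto\text{state}$, and simultaneous hits have codimension two. The map from one hit to the next preserves the flux, so by Poincar\'e recurrence hits almost never accumulate in finite time. Thus for almost every $E$ we obtain a flow $\Phi_t$ preserving $\mu_E$ (compare \cite{MPPP}). We discard null sets of energies without further mention. Almost every orbit does hit the wall, since the center of mass moves uniformly during a flight. A finite orbit segment with regular hits depends continuously on the vessel.

Each connected component of $\Sigma_E$ is invariant. The flow on a component is \emph{weakly mixing} if its only $L^2$ eigenfunctions are the constants. This implies ergodicity.

\begin{theorem}\label{main}
Let $d\ge3$ and let $\varphi$ be a potential. There is a dense $G_\delta$ set $\mathcal G$ of vessels in $\R^d$ with the following property. For every $\Omega\in\mathcal G$, every $N\ge2$ and almost every $E$, the flow of $N$ particles in $\Omega$ is weakly mixing on each connected component of $\Sigma_E$.
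\end{theorem}

\section{Proof of generic weak mixing}
Fix $N$ and the following \emph{test data}:
\begin{itemize}
\item a closed ball $B\subset\R^{dN}$ on which $V$ is finite;
\item a compact interval $I$ with $\min I>\max_BV$;
\item a real continuous function $g(q,\theta)$, supported in $\mathcal S=B\times\mathbb S^{dN-1}$, with $\int g\,dq\,d\theta=0$.
\end{itemize}
For $E\in I$ put $f_E=g\,(E-V)^{1-dN/2}$. These functions are uniformly bounded and $\int f_E\,d\mu_E=0$. For a vessel with $B\subset\Omega^N$ let $c_E(t)=\int f_E\cdot f_E\circ\Phi_t\,d\mu_E$ and
\begin{equation}\label{D}
D_T(\Omega)=\int_I\frac2T\int_0^T\Big(1-\frac tT\Big)c_E(t)^2\,dt\,dE .
\end{equation}
By dominated convergence $D_T$ is continuous in $\Omega$. Let $\sigma_E$ be the spectral measure of $f_E$. The Fourier transform of the weight in \eqref{D} takes values in $[0,1]$, equals $1$ at the origin, and tends to $0$ elsewhere as $T\to\infty$. Hence
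\begin{equation}\label{W}
D_T\ \ge\ \lim_{T'\to\infty}D_{T'}=\int_I\sum_\lambda\sigma_E(\{\lambda\})^2\,dE .
\end{equation}
Our goal is to make $D_T$ small on a dense set of vessels. We first do this for a gas with random reflections.

Fix a small $\delta>0$. On a flat wall with outer normal $n$ take a Poisson process of intensity one, and keep the points which have no other point within distance $3$. At each kept point hollow out of the wall a spherical cap of radius $1/\delta$, whose opening is the unit disc about that point. A straight ray aimed at a fixed point of the wall, with direction $\omega$, comes back with a random direction $\omega'$. Call its law $K(\omega,d\omega')$.

By stationarity the ray is either reflected specularly or, with a fixed positive probability, enters a cap at a uniformly distributed point of the opening. In the second case let $b\perp\omega$ be the vector from the center of the sphere to the line of the ray, and let $\cos\gamma=\delta|b|$. Each reflection turns the ray by $2\gamma$ in the plane of $\omega$ and $b$. So it leaves after a finite number $m$ of reflections, with
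$$\omega'=\cos(2m\gamma)\,\omega-\sin(2m\gamma)\,b/|b| .$$
For fixed $m$ this is a local diffeomorphism in $b$ outside a null set. This gives the first two properties below. The third holds because the billiard in a cap preserves flux.
\begin{itemize}
\item[(K1)] $K(\omega,\cdot)$ is the sum of an atom at the specular direction and an absolutely continuous measure.
\item[(K2)] Every $\omega$ with $\omega\cdot n>0$ has a neighborhood $O$ for which there is a nonempty open set $O'$ such that $K$ has positive density on $O\times O'$.
\item[(K3)] $K$ carries the incoming flux to the outgoing flux.
\end{itemize}

In the \emph{random gas} in a smooth vessel, a particle hitting the wall keeps its speed and receives a new direction with law $K$, independently at each hit. By (K3) this defines a Markov process $Z_t$ preserving $\mu_E$. Let $P_t$ be its semigroup, and define $D_T^*$ by \eqref{D} with $c_E(t)=\langle P_tf_E,f_E\rangle$. This is the autocorrelation of a stationary process, so \eqref{W} holds for $D^*_T$ too.

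An \emph{eigenfunction} of the random gas is a bounded $F$ on $\Sigma_E$ with $P_tF=e^{i\lambda t}F$, where $\lambda\in\R$. By stationarity $F(Z_t)-e^{i\lambda t}F(Z_0)$ has $L^2$ norm zero. So $e^{-i\lambda t}F$ is constant along almost every flight, and the boundary values of $F$ just before and just after a hit agree almost surely. By (K2) the incoming value is locally constant in the direction of the hitting particle, and so it does not depend on that direction. By (K3) the same is true of the outgoing value.

Thus both values are given by one function $\hat F$ of the \emph{reduced hit} $y=(i,u,q',v')$. Here $i$ is the hitting particle, $u$ its position on the wall, and $(q',v')$ the state of the other particles, which are inside $\Omega$. The speed $\kappa>0$ of particle $i$ is determined by $E$. For almost every flight from $y$ to $y_1$, of duration $t$,
\begin{equation}\label{fl}
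\hat F(y_1)=e^{i\lambda t}\hat F(y).
\end{equation}
We call $y$ \emph{pressing} if for some unit vector $e$ tangent to the wall at $u$,
\begin{equation}\label{pr}
\kappa^2\,\nabla^2\psi(e,e)+\nabla\psi\cdot w_i>0 .
\end{equation}

\begin{lemma}\label{glide}
Near a pressing hit $\hat F$ is almost everywhere constant, and the constant is $0$ if $\lambda\ne0$.
\end{lemma}

\begin{proof}
Work in a small product neighborhood, with $u$ in a patch $P$ of the wall. Choose an orthonormal frame on $P$, and let $e$ be a unit tangent field with constant coefficients satisfying \eqref{pr}. Launch particle $i$ in the direction $e\cos s-n\sin s$. The function $t\mapsto\psi(q_i(t))$ vanishes at $0$ and has derivative $-\kappa|\nabla\psi|\sin s$ there. For $s=0$ its second derivative at $0$ is the left side of \eqref{pr}. The implicit function theorem, applied to $\psi(q_i(t))/t$, shows that the next hit occurs at a time $t(s,y)$ which is smooth up to $s=0$, with $t=0$ and $\partial_st>0$ at $s=0$.

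The flights therefore define local diffeomorphisms $T_{e,s}$ of the reduced hits, with $T_{e,0}$ the identity. By \eqref{fl}, $\hat F\circ T_{e,s}=e^{i\lambda t}\hat F$ for almost every $(e,s)$ with $s>0$ small. By continuity in $L^1_{\rm loc}$ this holds for all such $(e,s)$. Differentiating at $s=0$ we get, in the sense of distributions,
$$(\kappa\,e\cdot\partial_u+X_u)\hat F=i\lambda\hat F,\qquad X_u=\sum_{j\ne i}\big(v_j\cdot\partial_{q_j}+w_j\cdot\partial_{v_j}\big).$$
The set of admissible $e$ is open and symmetric under $e\mapsto-e$. Hence $\hat F$ does not depend on $u$, and $X_u\hat F=i\lambda\hat F$ for every $u\in P$. Subtracting two of these equations gives
\begin{equation}\label{dif}
\sum_{j\ne i}\big(\nabla\varphi(q_j-u)-\nabla\varphi(q_j-u_0)\big)\cdot\partial_{v_j}\hat F=0\qquad(u,u_0\in P).
\end{equation}

Fix $u_0$. We claim that for some $q'\in\R^{d(N-1)}$ the coefficient vectors in \eqref{dif} span $\R^{d(N-1)}$ as $u$ varies. Take distinct points $p_j\in P$, $j\ne i$, different from $u_0$. Since $\varphi\to\infty$ at $0$, there are arbitrarily small $s$ with $|\varphi'(s)|$ arbitrarily large. Put $q_j=p_j-\frac s2n(p_j)$. As $s\to0$, the directions from $q_j$ to the points $u\in P$ with $|u-q_j|=s$ approach all the directions at angle $\pi/3$ from $n(p_j)$, and these span $\R^d$.

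Now let $(c_j)$ be vectors with $\max|c_j|=|c_l|=1$. For some $u$ with $|u-q_l|=s$, the number $|c_l\cdot\nabla\varphi(q_l-u)|$ is at least a fixed multiple of $|\varphi'(s)|$. All other terms in the product of $(c_j)$ with the coefficient vector stay bounded. So this product is nonzero, which proves the claim.

Choose $d(N-1)$ values of $u$ which give a basis. The determinant is an analytic function of $q'$ on a connected domain, so it is nonzero almost everywhere. Hence \eqref{dif} shows that $\hat F$ does not depend on $v'$. What remains is $v'\cdot\partial_{q'}\hat F=i\lambda\hat F$ for an open set of $v'$. This forces $\partial_{q'}\hat F=0$ and $\lambda\hat F=0$.
\end{proof}

The following topological fact will let us compare the constants given by Lemma \ref{glide}.

\begin{lemma}\label{top}
Let $U$ be a connected component of $\{q\in\overline\Omega^N:V(q)<E\}$. The set $U_\partial$ of configurations in $U$ with a particle on the wall is connected.
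\end{lemma}

\begin{proof}
For $q\in U$ let $A_q$ be the compact set of $\tau\in\R^d$ such that $q_i+\tau\in\overline\Omega$ for all $i$. Let $C_q$ be the component of $0$ in $A_q$. Since $V$ is translation invariant, $q+C_q\subset U$. The points of $\partial C_q$ are exactly the $\tau\in C_q$ for which $q+\tau\in U_\partial$.

The complement of $A_q$ is a union of translates of the exterior of $\Omega$, so it is connected. Every component of $A_q$ meets the closure of this complement, so $\R^d\setminus C_q$ is connected too. The space $\R^d$ is unicoherent: two closed connected sets which cover it have connected intersection. Hence $\partial C_q$ is connected.

Suppose that $U_\partial$ is split into two nonempty relatively closed parts, and label $q\in U$ by the part containing $q+\partial C_q$. Both labels occur. If $q^k\to q$ in $U$, every Hausdorff limit of the sets $C_{q^k}$ is connected, contains $0$ and lies in $A_q$, so it lies in $C_q$. Therefore limits of points of $\partial C_{q^k}$ lie in $\partial C_q$. Thus each label defines a closed subset of $U$, which contradicts the connectedness of $U$.
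\end{proof}

We say that a smooth vessel has \emph{no returns} if, for almost every $E$, the random gas almost surely never hits the same point of the wall twice.

\begin{lemma}\label{ret}
Every smooth vessel is a $C^\infty$ limit of vessels with no returns.
\end{lemma}

\begin{proof}
Let $\psi_a=\psi+\eta\sum_\alpha a_\alpha x^\alpha/|\alpha|!$, where $\eta$ is small and the $a_\alpha$ are independent and uniform in $[-1,1]$. We show that almost every $a$ works. Let $y_0,y_1,\dots$ be the outgoing states at successive hits and $x_0,x_1,\dots$ the points hit. We let the energy vary and give $y_0$ an absolutely continuous law. By (K3) every $y_l$ then has an absolutely continuous law. It suffices to prove by induction on $k\ge1$ that $x_k\ne x_0$ almost surely. For given $k$ we condition on the coefficients of degree greater than $2k+2$, so that $a$ is finite dimensional.

Consider a flight which starts with a hit of particle $i$ and ends with a hit of particle $j$. Adding a vector $\zeta$ to all initial velocities adds $t\zeta$ to all positions in the free flow. The $\zeta$ for which $q_j(t)+t\zeta=q_i(0)$ for some $t>0$ lie on a curve. Hence $x_1\ne x_0$ almost surely.

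Next we show that for almost every $a$ and almost every flight, the end point has nonzero derivative with respect to the initial direction of particle $i$. If the derivative vanishes, then the initial state $z$ and the duration $t$ satisfy
\begin{equation}\label{Z}
v_j(t)\wedge\partial_\xi q_j(t)=0\quad\text{for all variations $\xi\perp v_i$ of $v_i$.}
\end{equation}
These are analytic conditions on the connected space of all pairs $(z,t)$ for the free flow. They do not hold identically, because
$$\partial_\xi q_i(t)=t\xi+O(t^2),\qquad \partial_\xi q_j(t)=\tfrac16t^3\,\nabla^2\varphi(q_j-q_i)\,\xi+O(t^4)\quad(j\ne i),$$
where $\nabla^2\varphi\not\equiv0$ and $v_j$ is arbitrary. So \eqref{Z} defines a null set. When $q_i(0)\ne q_j(t)$, the equations $\psi_a(q_i(0))=\psi_a(q_j(t))=0$ are independent affine conditions on $a$. Hence the manifold of triples $(a,z,t)$ satisfying them projects submersively to the pairs $(z,t)$, and \eqref{Z} defines a null set in it too. Regular flights form an open subset of this manifold, which proves the assertion.

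Now let $k\ge2$. By induction $x_0,\dots,x_{k-1}$ are almost surely distinct. Fix which of the hits $1,\dots,k-1$ are specular. By (K1) we may take as parameters $a$, $y_0$ and the outgoing directions at the other hits, with Lebesgue measure. Where all hits are regular, $x_k-x_0$ is a smooth function of the parameters. If it vanishes on a set of positive measure, then so does its differential at almost every point of that set.

At such a point we can vary the outgoing direction at $x_{k-1}$ arbitrarily, keeping the earlier motion fixed. If that hit is not specular, the direction is a parameter. If it is specular, we vary $a$ so as to tilt the wall at $x_{k-1}$, while the $1$-jets of $\psi_a$ at $x_0,\dots,x_{k-2}$ stay fixed. In both cases the wall does not move at $x_k=x_0$. By the previous paragraph one of these variations moves $x_k$ to first order. This is a contradiction.
\end{proof}

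We can now construct vessels in which the random gas has almost no discrete spectrum.

\begin{lemma}\label{scal}
Let $\Omega_0$ be a smooth vessel with $B\subset\Omega_0^N$. There is a sequence of smooth vessels $\Omega_h$, $h\to0$, with no returns, which converges to $\Omega_0$ in $C^1$ and satisfies
$$\lim_{h\to0}\ \lim_{T\to\infty}D_T^*(\Omega_h)=0 .$$
\end{lemma}

\begin{proof}
Let $\chi_0$ be the $1$-periodic function equal to $\frac12(s-\frac12)^2$ on $[0,1]$. Let $\chi_\eta$ be its mollification at scale $\eta$, so that $\chi_\eta''=1$ outside the $\eta$-neighborhood of $\mathbb Z$. Put
$$\psi_{h,\eta}(x)=\psi_0(x)+c+h^{3/2}\sum_{l=1}^d\chi_\eta(x_l/h),\qquad|c|<h .$$
This is within $O(h^{1/2})$ of $\psi_0$ in $C^1$. Suppose that at a point of the wall two of the numbers $x_l/h$ are not within $\eta$ of $\mathbb Z$. The corresponding coordinate plane contains a unit vector $e$ tangent to the wall, and
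\begin{equation}\label{curv}
\nabla^2\psi_{h,\eta}(e,e)\ge h^{-1/2}-O(1).
\end{equation}
All other points are within $\sqrt d\,\eta h$ of one of the coordinate lines of the lattice $h\mathbb Z^d$. By Sard's theorem we can choose $c$ so that $\psi_{h,0}$ has finitely many zeros on these lines. For small $\eta$, therefore, \eqref{curv} holds on a set $W_h$ obtained by removing from the wall finitely many disjoint closed discs, of diameter less than $h$ and total area less than $h$. We define $\Omega_h$ by a further perturbation from Lemma \ref{ret}, so small that these properties persist.

Fix $E\in I$ and $\e>0$. Define $U$ and $U_\partial$ as in Lemma \ref{top}, for $\Omega_0$ and the component containing $B$. Choose a compact set $\mathcal S'\subset\mathcal S$ with $\mu_E(\mathcal S\setminus\mathcal S')<\e$, all of whose states have a regular first hit in $\Omega_0$. The configurations at these hits form a compact subset of $U_\partial$.

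Every point of $U_\partial$ has a small neighborhood of product form, which we call a \emph{box}. Its factors are balls for the interior particles, and cylinders in which the wall is a graph for the particles on the wall. We require $\sup V<E$ on a slightly larger box. By Lemma \ref{top} we can cover our compact set by finitely many boxes, any two of which are linked by a chain of boxes of the family in which consecutive members share a point of $U_\partial$. Choose $\kappa_0>0$ such that $V<E-2\kappa_0^2$ on all the larger boxes, and such that the hitting speeds of the states of $\mathcal S'$ exceed $2\kappa_0$.

Call a reduced hit for $\Omega_h$ \emph{good} if its configuration is in one of the boxes, $u\in W_h$ and $\kappa>\kappa_0$. For small $h$, \eqref{curv} shows that all hits with $u\in W_h$ and $\kappa>\kappa_0$ are pressing. We claim that for small $h$, independent of the eigenfunction $F$, the function $\hat F$ takes a single value on almost all good hits. If $\lambda\ne0$ this value is $0$ by Lemma \ref{glide}. Let $\lambda=0$.

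Two good hits of the same particle in the same box are joined by a path of pressing hits in the larger box. Indeed, first shrink $v'$ to $0$, and then move the particles. The path of $u$ can go around the removed discs, because the wall has dimension at least two. By Lemma \ref{glide} the two hits have the same value.

Suppose that both particles $i$ and $j$ can be on the wall in a given box. Put particle $i$ on $W_h$, moving inwards, and particle $j$ just inside $W_h$, moving outwards, both with speed greater than $\kappa_0$. This gives an open set of flights from good hits of $i$ to good hits of $j$. By \eqref{fl} there is thus one value for each box. Consecutive boxes in a chain share an open set of good hits when $h$ is small, and the claim follows.

For small $h$, the first hit in $\Omega_h$ of a state of $\mathcal S'$ is close to its first hit in $\Omega_0$, and occurs within a bounded time. It is good unless it falls outside $W_h$. By the bound on the flux, this happens on a set of measure $O(h)$. Hence for small $h$ every eigenfunction is constant on $\mathcal S$ outside a set of measure $2\e$.

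By the mean ergodic theorem, $\frac1T\int_0^Te^{-i\lambda t}P_tf_E\,dt$ converges to a function $F_\lambda$ which is an eigenfunction or zero. We have $|F_\lambda|\le\|f_E\|_\infty$ and $\sigma_E(\{\lambda\})=\int F_\lambda f_E\,d\mu_E$. Since $f_E$ has mean zero, $\sigma_E(\{\lambda\})\le4\e\|f_E\|_\infty^2$ for all $\lambda$. Therefore
$$\sum_\lambda\sigma_E(\{\lambda\})^2\le4\e\,\|f_E\|_\infty^2\|f_E\|_2^2 .$$
So this sum tends to $0$ with $h$ for almost every $E\in I$. It is bounded by $\|f_E\|_2^4$, and the lemma follows from \eqref{W} and dominated convergence.
\end{proof}

It remains to replace the random reflections by specular ones.

\begin{lemma}\label{real}
Let $\Omega$ be a smooth vessel with no returns and $B\subset\Omega^N$. There are random smooth vessels $\Omega^r$, $r\to0$, whose walls are graphs over $\partial\Omega$ of height $O(r)$ and slope $O(\delta)$, such that $\mathbb E\,D_T(\Omega^r)\to D_T^*(\Omega)$ for every $T$.
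\end{lemma}

\begin{proof}
Take a Poisson process of intensity $r^{1-d}$ on $\partial\Omega$, and keep the points with no other point within distance $3r$. At each kept point hollow out of the wall a cap of the sphere of radius $r/\delta$ which cuts the tangent plane in the disc of radius $r$ about that point. Round off the rims by removing material within distance $r^2$ of them. This gives $\Omega^r\supset\Omega$, with the stated height and slope.

Fix $E$. The square $c_E(t)^2$ is the integral of
$$f_E(z)f_E(z')f_E(\Phi_tz)f_E(\Phi_tz')$$
over two independent initial states $z,z'$ in $\mathcal S$. So it suffices to show that two gases started from such states, moving in the same random vessel $\Omega^r$, converge in law to two independent random gases in $\Omega$.

For two independent random gases, almost surely all hits are regular and only finitely many occur in a bounded time. Moreover all the points hit are distinct. Within each gas this is the hypothesis. Between the two gases it holds because they are independent and each point hit has a law without atoms.

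We prove convergence by induction on the hits of the pair, revealing the Poisson points only when they are needed. Inside $\Omega$ the flights are unchanged. When a particle reaches $\partial\Omega$ at $x$, what happens to it depends only on the Poisson points within $5r$ of $x$. By the induction hypothesis and the previous paragraph, with probability tending to one, $x$ is more than $10r$ away from all points hit earlier, and the hit is regular and not simultaneous with one of the other gas. The Poisson points near $x$ are then independent of the past.

After rescaling by $1/r$, the wall near $x$ converges in law to the flat wall used to define $K$, and the path of the particle converges to a straight ray. With probability tending to one the particle is back in $\Omega$ after a time $o(1)$, during which all positions, its speed and the other velocities change by $o(1)$. Its new direction has limit law $K$, conditionally on the past. The next flight depends continuously on its initial state almost everywhere, so the induction continues. Dominated convergence in $t$ and $E$ finishes the proof.
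\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $N$ and test data, and let $\mathcal U$ be the open set of vessels with $B\subset\Omega^N$. For $m\ge1$ let
$$\mathcal U_m=\{\Omega\in\mathcal U: D_T(\Omega)<1/m\text{ for some }T\}.$$
This set is open. To see that it is dense in $\mathcal U$, take a smooth $\Omega_0\in\mathcal U$ and a neighborhood of it, and choose $\delta$ small compared with this neighborhood. By Lemma \ref{scal} there are $\Omega_h$ close to $\Omega_0$ and $T$ with $D_T^*(\Omega_h)<1/m$. By Lemma \ref{real}, for small $r$ some realization of $\Omega_h^r$ lies in the neighborhood and satisfies $D_T<1/m$.

Consider all $N$, all rational $B$ and $I$, and for each $B$ a countable family of functions $g$ which is dense in the functions of mean zero in $L^2(\mathcal S)$. Let $\mathcal G$ be the intersection, over these data and all $m$, of the dense open sets
$$\mathcal U_m\cup\{\Omega:\Omega\notin\overline{\mathcal U}\}.$$
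It is a dense $G_\delta$ set.

Let $\Omega\in\mathcal G$. By \eqref{W}, for almost every $E$ and all our test data with $B\subset\Omega^N$ and $E\in I$, the spectral measure of $f_E$ has no atoms. Every $L^2$ eigenfunction $F$ of the flow on $\Sigma_E$ therefore satisfies
$$\int Fg\,dq\,d\theta=\int Ff_E\,d\mu_E=0 .$$
So $F$ is constant on $B\times\mathbb S^{dN-1}$. The interiors of these sets cover $\Sigma_E$. Hence $F$ is constant on each connected component, and the flow on each component is weakly mixing.
\end{proof}

\section{Generalizations}
The theorem also holds for mixtures, in which particle $i$ has mass $m_i$ and each pair has its own potential $\varphi_{ij}$. The equations remain invariant under translations and under adding a common velocity. One replaces $w_i$ by $w_i/m_i$, uses the mass-weighted norm to define $\theta$, and chooses $s$ separately for each $j$ in the last part of Lemma \ref{glide}. Intersecting countably many sets $\mathcal G$, we see that a typical vessel works for any prescribed countable family of gases at once.

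The proof has definite limits. The assumption $d\ge3$ is used to go around the removed discs in Lemma \ref{scal}, and we leave the planar case open. Lemmas \ref{glide} and \ref{ret} use the fact that an analytic force is felt at almost every distance, so they do not apply to hard balls or to potentials of finite range. Finally, we obtain neither an explicit vessel nor a rate of convergence, and we do not know whether any of these gases is mixing.

\begin{thebibliography}{MPPP}\footnotesize

\bibitem[ABS]{ABS} O.\ Angel, K.\ Burdzy and S.\ Sheffield, \emph{Deterministic approximations of random reflectors}, Trans.\ Amer.\ Math.\ Soc.\ 365 (2013).

\bibitem[BT]{BT} P.\ B\'alint and S.\ Troubetzkoy, \emph{Ergodicity of two hard balls in integrable polygons}, arXiv:math/0310331.

\bibitem[BLPS]{BLPS} L.\ Bunimovich, C.\ Liverani, A.\ Pellegrinotti and Yu.\ Suhov, \emph{Ergodic systems of $n$ balls in a billiard table}, Comm.\ Math.\ Phys.\ 146 (1992).

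\bibitem[CF]{CF} J.\ Chaika and G.\ Forni, \emph{Weakly mixing polygonal billiards}, arXiv:2003.00890.

\bibitem[DL]{DL} V.\ Donnay and C.\ Liverani, \emph{Potentials on the two-torus for which the Hamiltonian flow is ergodic}, Comm.\ Math.\ Phys.\ 135 (1991).

\bibitem[EPR]{EPR} J.-P.\ Eckmann, C.-A.\ Pillet and L.\ Rey-Bellet, \emph{Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures}, Comm.\ Math.\ Phys.\ 201 (1999).

\bibitem[F]{F} R.\ Feres, \emph{Random walks derived from billiards}, in Dynamics, ergodic theory, and geometry, MSRI Publ.\ 54, Cambridge University Press, 2007.\bibitem[GKI]{GKI} S.\ Goldstein, C.\ Kipnis and N.\ Ianiro, \emph{Stationary states for a mechanical system with stochastic boundary conditions}, J.\ Stat.\ Phys.\ 41 (1985).

\bibitem[GK]{GK} E.\ Gutkin and A.\ Katok, \emph{Weakly mixing billiards}, in Holomorphic dynamics (Mexico, 1986), Lecture Notes in Math.\ 1345, Springer, 1988.

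\bibitem[MT]{MT} A.\ M\'alaga Sabogal and S.\ Troubetzkoy, \emph{Weak-mixing polygonal billiards}, arXiv:1604.06348.

\bibitem[MPPP]{MPPP} C.\ Marchioro, A.\ Pellegrinotti, E.\ Presutti and M.\ Pulvirenti, \emph{On the dynamics of particles in a bounded region: a measure theoretical approach}, J.\ Math.\ Phys.\ 17 (1976).

\bibitem[MM]{MM} L.\ Markus and K.\ Meyer, \emph{Generic Hamiltonian dynamical systems are neither integrable nor ergodic}, Mem.\ Amer.\ Math.\ Soc.\ 144 (1974).

\bibitem[O]{O} OpenAI, \emph{Weak mixing of triangular billiards with an irrational angle}, preprint (2026), github.com/openai/math.

\bibitem[OU]{OU} J.\ Oxtoby and S.\ Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Annals of Math.\ (2) 42 (1941).

\bibitem[RT]{RT} V.\ Rom-Kedar and D.\ Turaev, \emph{Stable motions of high energy particles interacting via a repelling potential}, Comm.\ Math.\ Phys.\ 405 (2024).

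\bibitem[S1]{S1} N.\ Sim\'anyi, \emph{Ergodicity of hard spheres in a box}, Ergodic Theory Dynam.\ Systems 19 (1999).

\bibitem[S2]{S2} N.\ Sim\'anyi, \emph{Singularities and non-hyperbolic manifolds do not coincide}, Nonlinearity 26 (2013).

\bibitem[Sm]{Sm} G.\ Smirnov, \emph{First integrals of dense hard-ball gases}, arXiv:2608.29694.

\end{thebibliography}
\end{document}
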